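\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\def\R{{\mathbb R}}
\def\cN{{\mathcal N}}
\def\cE{{\mathcal E}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\parskip=6pt

\title[Improved blowup rates for the Euler equation]
{A subexponential Beale-Kato-Majda type estimate and improved lower bounds
on blowup rates for the 3D incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the H\"older seminorm of the vorticity of an Euler flow in $H^s(\R^3)$, $s>\frac52$, grows at most like $\exp(CI/\log I)$, where $I$ is the time integral in Constantin's blowup criterion. The known bound was $\exp(CI)$. As a result, at every finite time singularity, $\|u(t)\|_{H^s}$ exceeds the Chen-Pavlovi\'c rate $(T^*-t)^{-2s/5}$ by a power of $\log\log\frac1{T^*-t}$ along a sequence of times. If the singularity is of Type I, even in a time averaged sense, we raise the exponent $\frac{2s}5$ itself, pointwise in time. We also show that smooth sublinear self-similar profiles have similarity exponent at least $\frac12$.
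\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the speed at which a finite energy solution of the $3D$ Euler equations must grow if it loses its regularity in finite time.

The equations for the velocity $u$ and the pressure $p$ on $\R^3$ read
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \nabla\cdot u=0,\qquad u(\cdot,0)=u_0 .
\end{equation}
They are locally well-posed \cite{ka,kapo} in the class
\begin{equation}\label{class}
C([0,T];H^s)\cap C^1([0,T];H^{s-1}),\qquad s>\tfrac52 ,
\end{equation}
and $\|u(t)\|_{L^2}$ is conserved. By a solution we always mean a nonzero solution in this class. We say that it \emph{blows up at} $T^*$ if its maximal interval of existence is $[0,T^*)$ with $T^*<\infty$. By the Beale-Kato-Majda criterion \cite{bkm}, the vorticity $\omega=\curl u$ then satisfies $\int_0^{T^*}\|\omega\|_{L^\infty}dt=\infty$. Blowup from smooth data on $\R^3$ has been constructed in recent preprints; see \cite{swz} and the account \cite{zh} of a construction by OpenAI. We do not use these constructions.

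Fix $0<\delta<1$ with $\delta\le s-\frac52$, and let $[f]_\delta=\sup_{x\ne y}|f(x)-f(y)|/|x-y|^\delta$. We measure regularity in either of two ways:
\[
\text{(H)}\quad \cN(t)=[\omega(t)]_\delta,\ \ \nu=\delta;\qquad\qquad
\text{(S)}\quad \cN(t)=\|u(t)\|_{\dot H^s},\ \ \nu=s-\tfrac52 .
\]
In both cases we set
\begin{equation}\label{def-ell}
\ell(t)=\Big(\frac{\cN(t)}{\|u_0\|_{L^2}}\Big)^{-\frac2{5+2\nu}},\qquad
a(t)=\|u_0\|_{L^2}\,\ell(t)^{-\frac52},\qquad I(t)=\int_0^ta(t')\,dt' .
\end{equation}
In case (H), $\ell$ is the length scale of Constantin \cite{co}, without a cutoff at large scales. He showed that blowup forces $I(T^*)=\infty$. Chen and Pavlovi\'c \cite{cp} made this quantitative.

\begin{theorem}[\cite{cp}]\label{thm-cp}
Let $s=\frac52+\delta$, and let $I$ be as in case {\rm(H)}. Then every solution satisfies $\|u(t)\|_{H^s}\le\|u_0\|_{H^s}e^{C_\delta I(t)}$. If $u$ blows up at $T^*$, then $\|u(t)\|_{H^s}\ge c\,(T^*-t)^{-2s/5}$ for $t$ near $T^*$, with $c=c(\delta,\|u_0\|_{L^2})>0$.
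\end{theorem}

Two inequalities lie behind bounds of this kind, namely
\begin{equation}\label{basic}
\|Du(t)\|_{L^\infty}\le C\,a(t),\qquad\qquad
\Big|\frac d{dt}\log\cN(t)\Big|\le C\,\|Du(t)\|_{L^\infty}
\end{equation}
(see Lemma \ref{lm-grad} and the Appendix). They give
\begin{equation}\label{old}
\cN(t)\le\cN(0)\,e^{CI(t)}\qquad\text{and}\qquad a(t)\ge\frac c{T^*-t},
\end{equation}
where the second bound says that $\cN(t)\gtrsim(T^*-t)^{-1-2\nu/5}$.

The exponent $1+\frac25\nu$ has not been improved since. Constantin, Ignatova and Vicol \cite{civ} related it to the exponent of a self-similar singularity, and Ingimarson and Kukavica \cite{ik} proved the corresponding bound $\|D^k\omega(t)\|_{L^\infty}\gtrsim(T^*-t)^{-1-2k/5}$ for $k\ge1$. The strongest result known to us is due to Ingimarson \cite{in}:
\begin{equation}\label{ing}
\limsup_{t\to T^*}\,(T^*-t)^{1+\frac25k}\,\|D^k\omega(t)\|_{L^\infty}=\infty .
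\end{equation}
It comes without a rate. Its proof rests on the theorem of Chae and Wolf \cite{cw}, obtained by compactness, that the energy cannot concentrate into atoms under the Type I condition $\sup_t(T^*-t)\|Du(t)\|_{L^\infty}<\infty$.

Our first theorem shows that the single exponential in \eqref{old} is not the true growth rate. In Theorems \ref{thm-1} and \ref{thm-2}, the constants $C,c,R_0$ depend only on $\delta$ in case (H), and only on $s$ in case (S).

\begin{theorem}\label{thm-1}
In both cases {\rm(H)} and {\rm(S)}, every solution satisfies
\begin{equation}\label{main}
\cN(t)\le\cN(0)\,\exp\Big[\,\frac{C\,I(t)}{\log(2+I(t))}\,\Big]
\end{equation}
throughout its interval of existence.
\end{theorem}

The second theorem improves the blowup rate, with no assumption on the singularity.

\begin{theorem}\label{thm-2}
Suppose that $u$ blows up at $T^*$. In both cases {\rm(H)} and {\rm(S)},
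\begin{equation}\label{rate-mean}
I(t)\ge c\,\log\frac1{T^*-t}\,\log\log\frac1{T^*-t}\qquad\text{for all $t$ near $T^*$.}
\end{equation}
Moreover, for every $t\in[0,T^*)$ and $R\ge R_0$ there is a time $t'$ with
\begin{equation}\label{rate-window}
\frac{T^*-t}R\le T^*-t'\le T^*-t,\qquad a(t')\ge c\,\frac{\log\log R}{T^*-t'} .
\end{equation}
In particular,
\begin{equation}\label{rate-limsup}
\limsup_{t\to T^*}\Big(\frac{T^*-t}{\log\log\frac1{T^*-t}}\Big)^{1+\frac25\nu}\cN(t)\ge c\,\|u_0\|_{L^2}^{-\frac25\nu}.
\end{equation}
\end{theorem}

By interpolation, \eqref{rate-limsup} also holds with $\|D^k\omega\|_{L^\infty}$ and $k$ in place of $\cN$ and $\nu$, which sharpens \eqref{ing}.

For Type I singularities we gain a power of $T^*-t$, and the bound holds at every time. It is enough to assume the Type I condition on average.

\begin{theorem}\label{thm-3}
There is an absolute constant $C_0$ with the following property. Suppose that $u$ blows up at $T^*$ and that, for some $M\ge2$,
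\begin{equation}\label{type1}
\int_0^t\|Du(t')\|_{L^\infty}\,dt'\le M\log\frac1{T^*-t}\qquad\text{for all $t$ near $T^*$.}
\end{equation}
Let $\kappa=M^{-C_0M}$. Then there are $C_u,c_u>0$ such that for all $t<T^*$,
\begin{equation}\label{morrey}
\int_{B_r(y)}|u(x,t)|^2\,dx\le C_u\,r^\kappa\qquad\text{for all } y\in\R^3,\ r>0,
\end{equation}
and, in both cases {\rm(H)} and {\rm(S)},
\begin{equation}\label{rate-power}
\cN(t)\ge c_u\Big(\frac1{T^*-t}\Big)^{1+\frac{2\nu}{5-\kappa}} .
\end{equation}
\end{theorem}

The bound \eqref{morrey} strengthens the theorem of \cite{cw} on $\R^3$ from the absence of atoms to a positive local dimension of the limiting energy measure. Leslie and Shvydkoy \cite{ls} obtained dimension bounds under different hypotheses, on $L^q_tL^p_x$ norms of $u$.

Finally, for smooth self-similar singularities the factor $\frac25$ can be replaced by $\frac12$. A profile with similarity exponent $\gamma>0$ is a solution of
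\begin{equation}\label{profile}
(1-\gamma)U+\big((\gamma y+U)\cdot\nabla\big)U+\nabla P=0,\quad \nabla\cdot U=0,\quad \lim_{|y|\to\infty}\frac{|U(y)|}{|y|}=0 .
\end{equation}
In \cite{civ}, the bound $\gamma\ge\frac12$ is proved for profiles that have an outgoing property or are axisymmetric. For $C^\infty$ profiles, neither assumption is needed.

\begin{theorem}\label{thm-4}
If $0<\gamma<\frac12$, every $C^\infty$ solution $U$ of \eqref{profile} on $\R^3$ is constant.

Consequently, suppose that $u$ blows up at $T^*$ and that, for some $\gamma>0$, the fields $(T^*-t)^{1-\gamma}u(x_*+(T^*-t)^\gamma y,t)$ converge locally uniformly to a nonconstant $C^\infty$ solution of \eqref{profile}. Then $\cN(t)\ge c_u(T^*-t)^{-1-\nu/2}$ for $t$ near $T^*$.
\end{theorem}

The idea behind Theorems \ref{thm-1} and \ref{thm-3} is as follows. The bounds \eqref{old} are saturated when a fixed amount of energy passes to smaller and smaller scales. Because the flow preserves volume, most particles that carry vorticity at one scale cannot follow to the next. By Kelvin's theorem they keep their circulation. If passing through one scale increases $I$ by about $M$, we show that these particles retain a fraction $e^{-CM}$ of the energy until the final time. This can happen at no more than $e^{CM}$ scales, so passing through $N$ scales requires $I\gtrsim N\log N$.

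The conflict between shrinking vorticity and volume preservation already underlies \cite{cw}. Adding up, over many scales, contributions that persist until the final time is the strategy of Tao \cite{tao} for the Navier-Stokes equations. Averaging the stretching over trajectories is in the spirit of Crippa and De Lellis \cite{cdl}. Theorem \ref{thm-4} uses Yomdin's theorem \cite{yo}, much as Klapper and Young \cite{ky} did to bound dynamo growth rates.

We do not determine the optimal rate. For a general singularity, we do not know whether the exponent $1+\frac25\nu$ can be raised, nor whether $(T^*-t)^{1+2\nu/5}\cN(t)$ tends to infinity as a full limit. Note also that \eqref{main} has the same norm on both sides. We do not claim a subexponential bound on the $H^s$ norm in terms of the H\"older length scale.

\subsection*{Notation}
We write $|Du|$ for the operator norm, $B_r=B_r(0)$, and $P_j$ for the homogeneous Littlewood-Paley projections. We fix a smooth $\phi\ge0$ with support in $B_1$ and integral one, and put $\phi_\rho=\rho^{-3}\phi(\cdot/\rho)$. Solutions are $C^1$ in $(x,t)$. Hence the flow maps are volume preserving $C^1$ diffeomorphisms, and Kelvin's theorem and the Cauchy formula for $\omega$ hold; see \cite{mb}.

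\section{Proof of Theorem \ref{thm-1}}\label{sec-2}

Replacing $u$ by $\mu u(x,\mu t)$ for a suitable $\mu>0$, we assume in this section that $\|u_0\|_{L^2}=1$. In case (S) we take $\delta=\min\{\frac12,\nu\}$. Put
\[
\theta(t)=\frac{\|\omega(t)\|_{L^\infty}}{a(t)},\qquad q=2+\frac5\delta,\qquad\beta=\frac1q,\qquad
g_\sigma(x,t)=\sup_{B_\sigma(x)}|Du(\cdot,t)| .
\]
The Biot-Savart law and Bernstein's inequality give
\begin{equation}\label{LP}
\|P_jDu\|_{L^\infty}\le C\min\big\{2^{\frac52j},\ \|\omega\|_{L^\infty},\ 2^{-j\nu}\cN\big\}
=Ca\min\big\{(2^j\ell)^{\frac52},\ \theta,\ (2^j\ell)^{-\nu}\big\}.
\end{equation}
Since $\delta\le\nu$ and $\delta<1$, it follows that
\begin{equation}\label{holder}
[Du]_\delta\le C\sup_j2^{j\delta}\|P_jDu\|_{L^\infty}\le Ca\,\ell^{-\delta}.
\end{equation}

The first lemma shows that $Du$ can be comparable to $a$ only on a small set.

\begin{lemma}\label{lm-grad}
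At every time, and for every $\sigma>0$,
\[
\theta\le C,\qquad\|Du\|_{L^\infty}\le Ca\,\theta^{\frac12},\qquad\|g_\sigma\|_{L^q}\le Ca\,(\ell+\sigma)^{3\beta}.
\]
\end{lemma}

\begin{proof}
Summing \eqref{LP} over $j$ gives $\|Du\|_{L^\infty}\le Ca$, and so $\theta\le C$. The last minimum in \eqref{LP} is at most $\theta^{1/2}\min\{(2^j\ell)^{5/4},(2^j\ell)^{-\nu/2}\}$. Summing again gives the second bound.

Let $m(x)=\|u\|_{L^2(B_{\ell+\sigma}(x))}\le1$. For $y\in B_\sigma(x)$ and $0<\rho\le\ell$, we compare $Du$ with $\phi_\rho*Du$ and use \eqref{holder}. This gives
\[
|Du(y)|\le C\rho^{-\frac52}m(x)+Ca\,(\rho/\ell)^\delta .
\]
The choice $\rho=\ell\,m(x)^{2/(5+2\delta)}$ yields $g_\sigma(x)^q\le Ca^qm(x)^2$, which is trivial if $m(x)=0$. Finally, $\int m^2dx=|B_{\ell+\sigma}|$.
\end{proof}

The next lemma shows that vorticity near a weakly stretched trajectory can still be detected at the final time.

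\begin{lemma}\label{lm-loop}
Let $0\le t_0\le t_1\le T$, and let $y(t)$ be a particle trajectory with
\[
\int_{t_0}^{t_1}g_\sigma(y(t),t)\,dt\le K .
\]
Let $\Omega=\|\omega(t_0)\|_{L^\infty}$, and assume that $\omega(t_0)\cdot\xi\ge\Omega/2$ on $B_\sigma(y(t_0))$ for some unit vector $\xi$. Put $\rho=\frac1{16}\sigma e^{-4K}$. There is an absolute constant $c_1>0$ such that if $T-t_1\le c_1\Omega\rho^5$, then
\[
\|\phi_\rho*u(T)\|_{L^\infty}\ge\tfrac12\,\Omega\rho .
\]
\end{lemma}

\begin{proof}
Consider a particle whose distance from $y(t)$ equals $d<\sigma e^{-K}$ at some time in $[t_0,t_1]$. By Gronwall's inequality and continuity, its distance from $y(t)$ is at most $de^K<\sigma$ on all of $[t_0,t_1]$. The derivative of the flow map along it is therefore bounded by $e^K$. The Cauchy formula then gives
\begin{equation}\label{om-bd}
|\omega(t_1)|\le\Omega e^K\qquad\text{on }B_{\sigma e^{-K}}(y(t_1)).
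\end{equation}

Take the circle of radius $\rho_0=\frac12\sigma e^{-2K}$ around $y(t_0)$ in the plane orthogonal to $\xi$. With the right orientation, the circulation of $u(t_0)$ along it is at least $\frac\pi2\Omega\rho_0^2$. Its image $\Gamma$ under the flow at time $t_1$ lies within distance $\frac12\sigma e^{-K}$ of $y(t_1)$ and has length $|\Gamma|\le2\pi\rho_0e^K$. By Kelvin's theorem, it carries the same circulation.

Let $|h|\le\rho=\frac18\rho_0e^{-2K}$. Apply Stokes' theorem to the strip swept out between $\Gamma$ and $\Gamma-h$. By \eqref{om-bd}, the circulations of $u(t_1)$ along these two loops differ by at most $\Omega e^K|\Gamma|\rho\le\frac\pi4\Omega\rho_0^2$. Averaging in $h$, we obtain
\[
\oint_\Gamma\phi_\rho*u(t_1)\cdot dx\ \ge\ \frac\pi4\Omega\rho_0^2\ \ge\ \Omega\rho\,|\Gamma| .
\]
From now on we keep $\Gamma$ fixed. The pressure does not contribute to an integral over a closed loop, so \eqref{euler} and $\|u\|_{L^2}=1$ imply
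\[
\Big|\frac d{dt}\oint_\Gamma\phi_\rho*u\cdot dx\Big|\le|\Gamma|\,\|\phi_\rho*\dv(u\otimes u)\|_{L^\infty}\le C\rho^{-4}|\Gamma| .
\]
If $c_1$ is small, the integral at time $T$ is thus at least $\frac12\Omega\rho|\Gamma|$.
\end{proof}

The energy limits the number of scales at which this can happen.

\begin{lemma}\label{lm-square}
For $v\in L^2(\R^3)$, we have $\int_0^\infty\rho^3\|\phi_\rho*v\|_{L^\infty}^2\frac{d\rho}\rho\le C\|v\|_{L^2}^2$.
\end{lemma}

\begin{proof}
By Fourier inversion and the Cauchy-Schwarz inequality,
\[
\|\phi_\rho*v\|_{L^\infty}^2\le C\int\frac{|\widehat\phi(\rho\zeta)|}{\rho|\zeta|}\,d\zeta\ \int|\widehat v(\zeta)|^2\,\rho|\zeta|\,|\widehat\phi(\rho\zeta)|\,d\zeta .
\]
The first integral equals $C\rho^{-3}$, and $\int_0^\infty|\zeta||\widehat\phi(\rho\zeta)|\,d\rho\le C$ for all $\zeta\ne0$.
\end{proof}

We now prove Theorem \ref{thm-1} at $t=T$, and write $I=I(T)$. In view of \eqref{old}, we may assume that $I\ge I_0$ for a large constant $I_0$. It then suffices to show that
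\begin{equation}\label{goal}
\log\frac{\ell(0)}{\ell(T)}\le\frac{CI}{\log I}.
\end{equation}
Let $M=\epsilon\log I$. The constant $\epsilon>0$ is fixed in Step 3, and $I_0$ is chosen afterwards, so $M$ is as large as we need.

\noindent{\bf Step 1. A monotone length scale.}
Define
\[
r(t)=\ell(t)\,\theta(t)^{\frac1\delta},\qquad\quad\lambda(t)^\beta=\ell(T)^\beta+\int_t^Ta\,r^\beta\,dt' .
\]
Then $\lambda$ is $C^1$ and strictly decreasing. Note that $\beta/\delta\le\frac15$ and $\theta\le C$. Hence \eqref{basic} and Lemma \ref{lm-grad} give $|(\ell^\beta)'|\le Ca\,\theta^{1/2}\ell^\beta\le Ca\,r^\beta$, and therefore
\begin{equation}\label{ell-lam}
\ell(t)\le C\lambda(t).
\end{equation}
We use $n(t)=\log(\lambda(0)/\lambda(t))$ as a new time variable, and put $N=n(T)$. Then
\begin{equation}\label{dn}
dn=q\,(r/\lambda)^\beta\,a\,dt,\qquad\quad\log\frac{\ell(0)}{\ell(T)}\le N+C .
\end{equation}

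\noindent{\bf Step 2. Good times.}
For $t_0\in[0,T]$, define $t_1=t_1(t_0)$ by $n(t_1)=\min\{n(t_0)+\log I,\,N\}$. Write $\lambda_0=\lambda(t_0)$ and $r_0=r(t_0)$. Either $t_1=T$ or $\lambda(t_1)=\lambda_0/I$. In both cases, \eqref{ell-lam} gives
\begin{equation}\label{remaining}
T-t_1=\int_{t_1}^T\ell^{\frac52}a\,dt\le CI^{-\frac32}\lambda_0^{\frac52}.
\end{equation}
We call $t_0$ \emph{good} if
\begin{equation}\label{good}
(r_0/\lambda_0)^\beta\ge\frac1M\qquad\text{and}\qquad\int_{t_0}^{t_1}a\,dt\le e^M .
\end{equation}
By \eqref{dn}, the first condition fails on a set of $dn$-measure at most $qI/M$. By Fubini's theorem, $\int\big(\int_{t_0}^{t_1}a\,dt\big)\,dn(t_0)\le I\log I$. So the second condition fails on a set of $dn$-measure at most $e^{-M}I\log I=I^{1-\epsilon}\log I$.

\noindent{\bf Step 3. Every good time leaves a trace in $u(T)$.}
Let $t_0$ be good, and let $\Omega=\|\omega(t_0)\|_{L^\infty}$. Since $q\delta\le7$, \eqref{ell-lam} and \eqref{good} imply
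\begin{equation}\label{Om}
\Omega=r_0^\delta\,\ell(t_0)^{-\frac52-\delta}\ge cM^{-7}\lambda_0^{-\frac52}.
\end{equation}
By \eqref{holder}, $[\omega(t_0)]_\delta\le C\Omega r_0^{-\delta}$. So there are a unit vector $\xi$ and a ball of radius $2c_0r_0$, centered at a maximum point of $|\omega(t_0)|$, on which $\omega(t_0)\cdot\xi\ge\Omega/2$. Here $c_0>0$ is a constant. Let $S$ be the concentric ball of radius $c_0r_0$, and let $\sigma=e^{-qM}\lambda_0$. Then $(\sigma/r_0)^\beta\le Me^{-M}$, and in particular $\sigma\le c_0r_0$.

Let $X(\cdot,t)$ be the flow map starting at time $t_0$. It preserves volume, so H\"older's inequality and Lemma \ref{lm-grad} give
\begin{align*}
\frac1{|S|}\int_Sg_\sigma(X(y,t),t)\,dy
&\le Ca\min\Big\{\theta^{\frac12},\Big(\frac\ell{r_0}\Big)^{3\beta}\Big\}+Ca\Big(\frac\sigma{r_0}\Big)^{3\beta}\\
&\le Ca\Big(\frac r{r_0}\Big)^\beta+CaM^3e^{-3M}.
\end{align*}
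In the second line, we bounded the minimum by $\theta^{1/3}(\ell/r_0)^\beta$ and used $\theta^{1/3}\le C\theta^{\beta/\delta}$. By \eqref{good}, the integral of the right side over $[t_0,t_1]$ is at most
\[
C(\lambda_0/r_0)^\beta+CM^3e^{-2M}\le C_1M .
\]
Hence some trajectory starting in $S$ satisfies the integral hypothesis of Lemma \ref{lm-loop} with $K=C_1M$. The hypothesis on $\omega(t_0)\cdot\xi$ holds because $\sigma\le c_0r_0$. The radius in that lemma is
\[
\rho=\mu\lambda_0,\qquad\mu=\tfrac1{16}e^{-(q+4C_1)M},
\]
and $\mu$ does not depend on $t_0$. By \eqref{Om}, there is a constant $C_2$, independent of $\epsilon$, such that
\[
\Omega\rho^5\ge e^{-C_2M}\lambda_0^{\frac52},\qquad\quad\Omega^2\rho^5\ge e^{-C_2M}.
\]
We fix $\epsilon=1/(2C_2)$, so that $e^{-C_2M}=I^{-1/2}$. Then \eqref{remaining} gives $T-t_1\le c_1\Omega\rho^5$ for large $I_0$, and Lemma \ref{lm-loop} yields
\begin{equation}\label{trace}
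\rho^3\,\|\phi_\rho*u(T)\|_{L^\infty}^2\ge\tfrac14I^{-\frac12}\qquad\text{for }\rho=\mu\lambda(t_0).
\end{equation}

\noindent{\bf Step 4. Counting.}
The map $t_0\mapsto\rho=\mu\lambda(t_0)$ is injective and takes $dn$ to $d\rho/\rho$. By \eqref{trace} and Lemma \ref{lm-square}, the good times have $dn$-measure at most $CI^{1/2}$. Together with Step 2, this gives
\[
N\le\frac{qI}{\epsilon\log I}+I^{1-\epsilon}\log I+CI^{\frac12}\le\frac{CI}{\log I}.
\]
Now \eqref{goal} follows from \eqref{dn}, and Theorem \ref{thm-1} is proved. \qed

\section{Lower bounds on the blowup rate}

Here we deduce Theorem \ref{thm-2}. Write $\tau=T^*-t$.

By \eqref{basic}, $|(1/a)'|\le C$. Since $\int_0^{T^*}\|Du\|_{L^\infty}dt=\infty$, the function $a$ is unbounded near $T^*$. Hence $\tau a(t)\ge c$, as stated in \eqref{old}. Theorem \ref{thm-1}, started at any time $t_0$, gives
\begin{equation}\label{restart}
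\log\frac{a(t_1)}{a(t_0)}\le\frac{CJ}{\log(2+J)},\qquad J=\int_{t_0}^{t_1}a\,dt,\qquad t_0<t_1<T^* .
\end{equation}

Take $t_0=0$ and $t_1=t$. For small $\tau$, the left side is at least $\frac12\log\frac1\tau$, so
\[
I(t)\ge c\log\tfrac1\tau\,\log(2+I(t)).
\]
This gives first $I(t)\ge c\log\frac1\tau$, and then \eqref{rate-mean}.

Next let $t_0$ be arbitrary, and define $t_1$ by $T^*-t_1=(T^*-t_0)/R$. Let $G\ge c$ be the maximum of $\tau a$ on $[t_0,t_1]$. For \eqref{rate-window}, we must show that $G\ge c\log\log R$, so we may assume that $G\le\log\log R$. We have $J\le G\log R$, and $a(t_1)/a(t_0)\ge cR/G\ge R^{1/2}$ for $R\ge R_0$. The function $x/\log(2+x)$ is increasing for $x\ge0$, so \eqref{restart} implies
\[
\frac12\log R\le\frac{CG\log R}{\log(2+G\log R)}\le\frac{2CG\log R}{\log\log R}.
\]
This proves \eqref{rate-window}.

Finally, apply \eqref{rate-window} with $R=1/\tau$. Then $T^*-t'\ge\tau^2$, and so $\log\log R\ge\log\log\frac1{T^*-t'}-\log2$. Since $\cN=\|u_0\|_{L^2}^{-2\nu/5}a^{1+2\nu/5}$, we obtain \eqref{rate-limsup}. \qed

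For the assertion about $D^k\omega$, note that \eqref{LP} and \eqref{holder} remain true for $\cN=\|D^k\omega\|_{L^\infty}$ and $\nu=k$. So the function $a$ built from this norm is at least a constant times the one of case (H).

\section{The blowup rate under a Type I condition}

In this section we prove Theorem \ref{thm-3}. We can no longer use the H\"older seminorm, because \eqref{type1} does not control it at the natural scale. We use local energy estimates in its place. Constants are absolute unless they carry the subscript $u$. Put
\[
E(\rho,t)=\sup_{y\in\R^3}\int_{B_\rho(y)}|u(x,t)|^2\,dx .
\]
The first lemma is standard.

\begin{lemma}\label{lm-uloc}
If $|\int_t^{t'}\|u\|_{L^\infty}|\le\rho$, then $E(\rho,t)\le CE(\rho,t')$.
\end{lemma}

\begin{proof}
By scaling, let $\rho=1$, and write $E=E(1,\cdot)$. Let $\chi$ be a cutoff equal to $1$ on $B_1(y)$ and supported in $B_2(y)$. For any $\bar p=\bar p(t)$,
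\[
\frac d{dt}\int\chi|u|^2=\int\big(|u|^2+2(p-\bar p)\big)\,u\cdot\nabla\chi .
\]
In $p=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)$, split $u_iu_j$ into its parts inside and outside $B_4(y)$. The first part of $p$ has $L^2$ norm at most $C\|u\|_{L^\infty}E^{1/2}$. On $B_2(y)$, the gradient of the second part is at most
\[
C\int_{|x-y|>4}\frac{|u|^2}{|x-y|^4}\,dx\le CE\le C\|u\|_{L^\infty}E^{\frac12}.
\]
Hence $|\frac d{dt}\int\chi|u|^2|\le C\|u\|_{L^\infty}E$. Integrate in time, take the supremum in $y$, and apply Gronwall's inequality.
\end{proof}

We also need a version around a single point, and there the nonlocal pressure is an obstacle. Chae and Wolf \cite{cw} handle it by removing a harmonic part of the velocity. We use a weighted $H^{-1}$ norm of the vorticity for the same purpose. Let
\[
G_\rho=(1-\rho^2\Delta)^{-1},\qquad\psi_\rho=\rho\,G_\rho\omega,\qquad z_\rho=\rho\curl\psi_\rho=u-G_\rho u .
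\]
Then
\begin{equation}\label{split}
\omega=\rho^{-1}\psi_\rho+\curl z_\rho ,
\end{equation}
and we define
\[
\cE_\rho(y,t)=\int e^{-\frac{|x-y|}{2\rho}}\big(|\psi_\rho|^2+|z_\rho|^2\big)(x,t)\,dx .
\]

\begin{lemma}\label{lm-weight}
We have $\cE_\rho(y,t)\le C\int e^{-|x-y|/(2\rho)}|u(x,t)|^2dx$. Moreover, if $|\int_t^{t'}\|u\|_{L^\infty}|\le\rho$, then $\cE_\rho(y,t)\le C\cE_\rho(y,t')$.
\end{lemma}

\begin{proof}
Let $\rho=1$ and $y=0$, and drop the index $\rho$. Put $W=e^{-|x|/2}$ and $\|f\|_W^2=\int W|f|^2$. The kernel of $G$ is $e^{-|x|}/(4\pi|x|)$, and
\[
\big|W^{\frac12}(x)W^{-\frac12}(x')-1\big|\le|x-x'|\,e^{|x-x'|/4}.
\]
So for each of the $L^2$-bounded operators $A=G,\nabla G,\nabla^2G$, the kernel of $W^{1/2}AW^{-1/2}-A$ is dominated by an integrable function of $x-x'$. Therefore
\begin{equation}\label{Gbd}
G,\ \nabla G,\ \nabla^2G\quad\text{are bounded for }\|\cdot\|_W .
\end{equation}
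This proves the first claim.

Let $b=Gu$, so that $u=z+b$, $\psi=\curl b$, and $|b|+|Db|\le C\|u\|_{L^\infty}$. Then
\[
(u\cdot\nabla)u=F+\tfrac12\nabla|b|^2,\qquad F=(u\cdot\nabla)z+f,\qquad f=(z\cdot\nabla)b+\psi\times b .
\]
Thus $\partial_t\omega=-\curl F$. Since $\curl\curl=\nabla\dv-\Delta$ and $-\Delta G=1-G$, we get
\[
\partial_t\psi=-G\curl F,\qquad\partial_tz=-F+GF-\nabla\Pi,\qquad\Pi=G\dv F .
\]
We have $|f|\le C\|u\|_{L^\infty}(|z|+|\psi|)$ and $(u\cdot\nabla)z=\partial_i(u_iz)$. Hence, by \eqref{Gbd},
\[
\|f\|_W+\|\partial_t\psi\|_W+\|GF\|_W+\|\Pi\|_W\le C\|u\|_{L^\infty}\cE^{\frac12}.
\]
As $u$ and $z$ are divergence free,
\[
\int Wz\cdot\partial_tz=\frac12\int|z|^2u\cdot\nabla W+\int Wz\cdot(GF-f)+\int\Pi\,z\cdot\nabla W .
\]
Since $|\nabla W|\le W$, we conclude that $|\partial_t\cE|\le C\|u\|_{L^\infty}\cE$.
\end{proof}

Now fix a final time $T$, and let $d=\int_0^T\|u\|_{L^\infty}dt$. For $0<\rho\le d$, define $t_\rho$ by
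\[
\int_{t_\rho}^T\|u\|_{L^\infty}\,dt=\rho .
\]
The main lemma says that moderate stretching at one scale leaves energy behind.

\begin{lemma}\label{lm-behind}
There is an absolute constant $K_0$ such that the following holds. If $K\ge K_0$, $0<r\le d$, and $\int_{t_r}^{t_{r/K^3}}\|Du\|_{L^\infty}dt\le K$, then
\[
E(K^{-3}r,T)\le(1-e^{-20K})\,E(K^3r,T).
\]
\end{lemma}

\begin{proof}
Using the two scaling symmetries of \eqref{euler}, we assume that $r=1$ and $E(K^3,T)=1$. Put $\rho=K^{-3}$ and $\eta=e^{-20K}$, and suppose that the claim fails. After a translation,
\begin{equation}\label{conc}
\int_{B_\rho}|u(T)|^2>1-\eta,\qquad\quad\int_{B_{K^3}\setminus B_\rho}|u(T)|^2<\eta .
\end{equation}

\emph{A time with moderate gradient.} We have $\|G_1u(T)\|_{L^\infty}\le CE(1,T)^{1/2}\le C$. So $\|z_1(T)\|_{L^2(B_\rho)}\ge\frac12$ for large $K$. Lemmas \ref{lm-uloc} and \ref{lm-weight} then give
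\begin{equation}\label{lower}
E(1,t)\le C,\qquad\cE_1(0,t)\ge c\qquad\text{for }t_1\le t\le T .
\end{equation}
Comparing $u$ with $\phi_h*u$ for $h\le1$, we get $\|u\|_{L^\infty}\le Ch^{-3/2}+h\|Du\|_{L^\infty}$ at these times. Hence $\|u\|_{L^\infty}\le C(1+\|Du\|_{L^\infty}^{3/5})$. Since $\int_{t_1}^{t_\rho}\|u\|_{L^\infty}dt\ge\frac12$, there is a time $t'\in[t_1,t_\rho]$ at which $\|Du\|_{L^\infty}\le2K\|u\|_{L^\infty}$. It follows that
\begin{equation}\label{H}
\|Du(t')\|_{L^\infty}\le CK^{\frac52}.
\end{equation}

\emph{Small vorticity in a shell.} Let $\mathcal A=\{50K\rho\le|y|\le\frac12K^3\}$. For $y\in\mathcal A$, Lemma \ref{lm-weight} gives
\begin{equation}\label{shell}
\cE_\rho(y,t_\rho)\le C\int e^{-\frac{|x-y|}{2\rho}}|u(x,T)|^2dx\le C\eta .
\end{equation}
Indeed, $B_\rho$ contributes at most $Ce^{-25K}$, and the annulus in \eqref{conc} at most $\eta$. For $k\ge1$, the shell $kK^3\le|x|<(k+1)K^3$ is covered by $Ck^2$ balls of radius $K^3$, and it contributes at most $Ck^2e^{-kK^6/4}$.

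\emph{Transport back to time $t'$.} Let $X$ be the flow map from time $t'$ to time $t_\rho$, and let $Y=X^{-1}$. Then $|DX|,|DY|\le e^K$ and $|X(x)-x|\le1$. Put $\sigma=e^{-2K}$. By the Cauchy formula and a change of variables,
\[
(\phi_\sigma*\omega_i)(x,t')=\int\omega(y,t_\rho)\cdot\alpha(y)\,dy,\qquad\alpha(y)=\phi_\sigma(x-Y(y))\,\nabla Y_i(y).
\]
The field $\alpha$ is supported in $B_\rho(X(x))$, because $\sigma e^K<\rho$. In the sense of distributions, $\curl\alpha=\nabla[\phi_\sigma(x-Y)]\times\nabla Y_i$. Hence
\[
\rho^{-1}\|\alpha\|_{L^2}+\|\curl\alpha\|_{L^2}\le CK^3e^K\sigma^{-\frac32}+Ce^{2K}\sigma^{-\frac52}\le Ce^{7K}.
\]
By \eqref{split} and \eqref{shell}, we obtain
\[
|\phi_\sigma*\omega|(x,t')\le Ce^{7K}\eta^{\frac12}=Ce^{-3K}\qquad\text{if }X(x)\in\mathcal A .
\]
Every other point $x$ either satisfies $|x|>\frac12K^3-1$, or lies in $Y(B_{50K\rho})$, a set of volume $CK^{-6}$. At these points we use \eqref{H}. With the weight $W=e^{-|x|/2}$, we find
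\[
\|\phi_\sigma*\omega(t')\|_W\le Ce^{-3K}+CK^{\frac52}\big(e^{-K^3/16}+K^{-3}\big)\le CK^{-\frac12}.
\]
Finally, $\psi_1=G_1\curl u$ and $z_1=G_1\curl\curl u$. Split $u=\phi_\sigma*u+(u-\phi_\sigma*u)$ in these formulas. By \eqref{Gbd} and \eqref{H},
\[
\cE_1(0,t')^{\frac12}\le C\|\phi_\sigma*\omega(t')\|_W+C\sigma\|Du(t')\|_{L^\infty}\le CK^{-\frac12}.
\]
For large $K$, this contradicts \eqref{lower}.
\end{proof}

\begin{corollary}\label{cor-decay}
Let $M\ge2$ and $0<r<r_*\le d$, and assume that $\int_{t_{r_*}}^{t_r}\|Du\|_{L^\infty}dt\le M\log(r_*/r)$. Then
\[
E(r,T)\le2\|u_0\|_{L^2}^2\,(r/r_*)^{\kappa'},\qquad\kappa'=M^{-CM}.
\]
\end{corollary}

\begin{proof}
Let $K=C_*M\log M$, with $C_*$ an absolute constant so large that $K\ge K_0$ and $K\ge24M\log K$. Put $r_j=K^{-6j}r_*$, and let $J$ be the largest integer with $r_J\ge r$. If $J\ge1$, the integrals of $\|Du\|_{L^\infty}$ over the intervals $[t_{r_j},t_{r_{j+1}}]$, $0\le j<J$, add up to at most $12MJ\log K$. So at least $J/2$ of them are bounded by $K$.

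For each such $j$, Lemma \ref{lm-behind} at radius $K^{-3}r_j$ gives $E(r_{j+1},T)\le(1-e^{-20K})E(r_j,T)$. Since $E$ is monotone in the radius,
\[
E(r,T)\le\|u_0\|_{L^2}^2\exp\big(-\tfrac12Je^{-20K}\big),
\]
and this also holds if $J=0$. As $J+1>\log(r_*/r)/(6\log K)$, the claim follows with the exponent $e^{-20K}/(12\log K)\ge M^{-CM}$.
\end{proof}

We turn to Theorem \ref{thm-3}, and again write $\tau=T^*-t$. We combine the interpolation inequality $\|u\|_{L^\infty}\le C\|u_0\|_{L^2}^{2/5}\|Du\|_{L^\infty}^{3/5}$ with H\"older's inequality on dyadic time intervals. By \eqref{type1}, for small $\tau$,
\begin{equation}\label{travel}
\int_t^{T^*}\|u\|_{L^\infty}\,dt'\le C_u\sum_{k\ge0}(2^{-k}\tau)^{\frac25}\Big(M\log\frac{2^{k+1}}\tau\Big)^{\frac35}\le\tau^{\frac13}.
\end{equation}
By conservation of energy, it suffices to prove \eqref{morrey} for $r$ below a threshold that does not depend on time. Fix $T<T^*$. If $d\le\sqrt r$, then Lemma \ref{lm-uloc} gives
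\[
E(r,T)\le E(\sqrt r,T)\le CE(\sqrt r,0)\le C\|u_0\|_{L^\infty}^2r^{\frac32}.
\]
If $d>\sqrt r$, let $r_*=\sqrt r$. By \eqref{travel}, $t_r\le T^*-r^3$. Thus \eqref{type1} gives
\[
\int_0^{t_r}\|Du\|_{L^\infty}\,dt\le3M\log\frac1r=6M\log\frac{r_*}r ,
\]
and Corollary \ref{cor-decay} applies with $6M$ in place of $M$. This proves \eqref{morrey}.

The kernel of $P_j$ decays rapidly on the scale $2^{-j}$. So \eqref{morrey} improves \eqref{LP} to
\[
\|P_jDu\|_{L^\infty}\le C_u\min\big\{2^{j(5-\kappa)/2},\ 2^{-j\nu}\cN\big\}.
\]
Summing over $j$, we get $\|Du\|_{L^\infty}\le C_u\cN^m$ with $m=\frac{5-\kappa}{5-\kappa+2\nu}$. By \eqref{basic}, $|(\cN^{-m})'|\le C_u$. Since $\cN$ is unbounded near $T^*$, it follows that $\cN(t)^{-m}\le C_u\tau$. This is \eqref{rate-power}, and Theorem \ref{thm-3} is proved. \qed

\section{The blowup rate for self-similar singularities}

To prove Theorem \ref{thm-4}, we use Yomdin's theorem \cite{yo} in the following form. If $\Phi$ is a $C^\infty$ map of a compact Riemannian manifold into itself, and $\Gamma$ is a $C^\infty$ closed curve, then
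\begin{equation}\label{yomdin}
\limsup_{n\to\infty}\frac1n\log\operatorname{length}(\Phi^n\circ\Gamma)\le h_{\rm top}(\Phi),
\end{equation}
where $h_{\rm top}$ is the topological entropy.

Let $0<\gamma<\frac12$ and $V=\gamma y+U$. Equation \eqref{profile} becomes
\begin{equation}\label{V}
(V\cdot\nabla)V+\nabla Q=-(1-2\gamma)V,\qquad Q=P-\tfrac12\gamma(1-\gamma)|y|^2 .
\end{equation}
Suppose that $\curl U=\curl V$ does not vanish identically. Then there is a circle $\Gamma$ with $\oint_\Gamma V\cdot dy\ne0$. Choose $R$ so large that $\Gamma\subset B_R$ and $V\cdot y>0$ for $|y|=R$. Let $\chi\ge0$ be smooth, equal to $1$ on $B_R$, and supported in $B_{2R}$. We regard $-\chi V$ as a vector field on a large flat torus, and denote its flow by $\Phi_t$. For $t\ge0$, this flow maps $B_R$ into itself.

By \eqref{V}, the circulation obeys the self-similar form of Kelvin's theorem (see \cite{civ}):
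\[
\frac d{dt}\oint_{\Phi_t\circ\Gamma}V\cdot dy=-\oint_{\Phi_t\circ\Gamma}\Big((V\cdot\nabla)V+\tfrac12\nabla|V|^2\Big)\cdot dy=(1-2\gamma)\oint_{\Phi_t\circ\Gamma}V\cdot dy .
\]
As $V$ is bounded on $B_R$, the length of $\Phi_t\circ\Gamma$ is at least $ce^{(1-2\gamma)t}$. By \eqref{yomdin}, $h_{\rm top}(\Phi_1)\ge1-2\gamma>0$.

On the other hand, let $H=\frac12|V|^2+Q$ be the self-similar Bernoulli function (cf.\ \cite{civ}). By \eqref{V}, we have $-\chi V\cdot\nabla H=(1-2\gamma)\chi|V|^2$. A nonstationary orbit stays in the support of $\chi$, and $H$ increases strictly along it. So every recurrent point of $\Phi_1$ is a fixed point. By Poincar\'e's recurrence theorem, every invariant probability measure is carried by the fixed points, and therefore has entropy zero. The variational principle gives $h_{\rm top}(\Phi_1)=0$, a contradiction.

Hence $\curl U=0$. Then $U$ is harmonic and sublinear, and so it is constant.

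For the second assertion, we now know that $\gamma\ge\frac12$. Let $U_t$ be the rescaled fields. The norm $\cN$, evaluated on $U_t$, equals $\varepsilon(t)=(T^*-t)^{1+\gamma\nu}\cN(t)$, and $\|P_jU_t\|_{L^\infty}\le C2^{-j(1+\nu)}\varepsilon(t)$. So the finite differences of $U_t$ with step $h$ and a fixed order larger than $1+\nu$ are bounded by $C|h|^{1+\nu}\varepsilon(t)$. If $\liminf_{t\to T^*}\varepsilon(t)=0$, the limit $U$ would be a sublinear polynomial, hence constant. Thus $\varepsilon(t)\ge c_u$ near $T^*$, which completes the proof of Theorem \ref{thm-4}. \qed

\appendix

\section{Proof of the second inequality in \eqref{basic}}

We show that, for any two times $t,t'$,
\begin{equation}\label{app}
\cN(t)\le\cN(t')\exp\Big(C\,\Big|\int_{t'}^t\|Du\|_{L^\infty}\Big|\Big).
\end{equation}
Then $\log\cN$ is locally Lipschitz, and the inequality holds almost everywhere.

In case (S), the commutator estimate of Kato and Ponce \cite{kapo} gives \eqref{app} for the norm $\|(1-\Delta)^{s/2}u\|_{L^2}$. Apply this to the solution $\mu^{-1}u(\mu x,t)$, multiply by $\mu^{5/2-s}$, and let $\mu\to\infty$.

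In case (H), let $x(t)$ and $y(t)$ be distinct trajectories. Along each of them, $\dot\omega=(\omega\cdot\nabla)u$. Hence
\[
\Big|\frac d{dt}\,\frac{\omega(x(t),t)-\omega(y(t),t)}{|x(t)-y(t)|^\delta}\Big|\le2\|Du\|_{L^\infty}[\omega]_\delta+\|\omega\|_{L^\infty}[Du]_\delta\le C\|Du\|_{L^\infty}[\omega]_\delta ,
\]
where we used the Schauder estimate $[Du]_\delta\le C[\omega]_\delta$. Integrate in time, take the supremum over all pairs of trajectories, and apply Gronwall's inequality. \qed

\end{document}
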